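# Learning a High-Dimensional Polytope from Log-Concave Samples in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of a polytope with $k$ facets in $\mathbb R^d$ from points drawn inside it, either uniformly or according to an unknown log-concave measure. We give an algorithm that attains relative error $\varepsilon$ in time $\exp(O(\log^8(dk/\varepsilon)))$, with no condition on the shape of the polytope. The same bound holds for learning an intersection of $k$ halfspaces under any log-concave distribution. When $k$ and $1/\varepsilon$ are polynomial in $d$, the earlier bounds known to us are $\exp(d^{\Omega(1)})$, even for Gaussian data. The algorithm treats each facet as a change-point in an unknown direction. A semidefinite program finds the directions roughly, and the jump of the density is then used to tighten the estimates. We also show that, in this generality, statistical query algorithms cannot run in polynomial time.

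**Key words.** Change-point, intersections of halfspaces, log-concavity, polytope, sum of squares, support estimation.

## 1. Introduction

Estimating a convex set from random points is an old problem in statistics; see Korostelev and Tsybakov (1993) and the review by Brunel (2018). In high dimensions, a general convex body requires $\exp(\Omega(\sqrt d))$ observations (Goyal and Rademacher, 2009). For a polytope with polynomially many facets, polynomially many observations suffice, and the difficulty is computational.

This paper gives a quasi-polynomial time algorithm for all such polytopes. Let $\ell_1,\dots,\ell_k$ be unknown nonconstant affine functions on $\mathbb R^d$. Let $\nu$ be an unknown measure with a log-concave density, possibly of infinite mass. We observe independent draws from $\mu$, where

$$P=\{x:\ell_j(x)\ge 0,\ j=1,\dots,k\},\qquad \mu=\frac{\nu(\,\cdot\,\cap P)}{\nu(P)}. \tag{1.1}$$

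We call $P$ a polytope even if it is unbounded. The task is to compute a set $\widehat P$ with $\nu(\widehat P\triangle P)\le\varepsilon\,\nu(P)$.

When $\nu$ is Lebesgue measure, this is the problem of learning a polytope from uniform samples. Frieze, Jerrum and Kannan (1996) solved it for parallelepipeds and asked about other bodies. Anderson, Goyal and Rademacher (2013) solved it for simplices. Both methods rely on a hidden product structure. The complexity for general polytopes with polynomially many facets has remained open, and we know of no earlier algorithm with running time $\exp(d^{o(1)})$.

When $\nu$ is a probability measure, the observations are the positive examples of an intersection of $k$ halfspaces. Without distributional assumptions, learning this class is cryptographically hard (Klivans and Sherstov, 2009). Baum (1990) and Blum and Kannan (1997) treated small $k$ under symmetric or uniform distributions. The closest later results are as follows.

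- For log-concave $\nu$ and hyperplanes through its mean, Vempala (2010a) obtained time $(dk/\varepsilon)^{O(k)}$.
- For Gaussian $\nu$, Klivans, O'Donnell and Servedio (2008) obtained $d^{O(\log k/\varepsilon^4)}$. Vempala (2010b) obtained $\mathrm{poly}(d,k,1/\varepsilon)+d\min\{k^{O(\log k/\varepsilon^4)},(k/\varepsilon)^{O(k)}\}$. Kontonis, Tzamos and Zampetakis (2019) used positive examples only, again with a power of $1/\varepsilon$ in the exponent.
- Under a margin condition, Patel and Vempala (2026) obtained time $\exp(\widetilde O(\sqrt d))$ from labeled examples.

For $k=d$ and $\varepsilon=1/d$, each of these bounds is $\exp(d^{\Omega(1)})$. Ours is $\exp(O(\log^8 d))$. It holds for every log-concave $\nu$ and uses only positive examples.

Our plan comes from Lee, Seo and Shin (2016), who studied high-dimensional regression with a possible change-point. They start from a crude bound on the threshold and improve it repeatedly. This works because, at a jump, the signal in a window is proportional to the width of the window. They also need no pretest for the presence of a jump. In (1.1), each facet is a possible jump of the density. We use the same linearity to turn a crude estimate into an accurate one, and we never decide which facets matter. Shrinking a band around a hyperplane is also familiar from the learning of a single halfspace (Awasthi, Balcan and Long, 2017).

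In Lee, Seo and Shin (2016) the threshold variable is observed, so a grid search is available. Here it is an unknown linear function, and the main new ingredient is the crude estimator. We solve a moment relaxation (Lasserre, 2001) of the search for a unit vector whose projections are bounded above on the sample. We then prove two facts about the means obtained by reweighting any one solution. They form a set of small Gaussian width, and small width forces one of them to have length nearly one.

Reweighting as a rounding method is due to Barak, Kelner and Steurer (2015) and Barak, Kothari and Steurer (2017). Diakonikolas, Hopkins, Pensia and Tiegel (2025) used a Gaussian comparison to analyze moment relaxations for sub-Gaussian data. The comparison that we need is due to Bizeul and Klartag (2025).

Section 2 defines the estimator and Section 3 illustrates it. Section 4 treats the preliminary step, and Section 5 gives the main error bounds. Section 6 proves a lower bound, and Section 7 states what remains open. Appendix A collects facts on log-concavity, and Appendices B–D contain the remaining proofs.

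### Notation

We write $|x|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $G$ for a standard Gaussian vector. For a set $K$, let $h_K(x)=\sup_{w\in K}w\cdot x$. For a probability measure $\mu$, the mean and standard deviation of $f$ are $\mu f$ and $\sigma_\mu(f)$, and $\mu_A=\mu(\cdot\mid A)$. The letters $c,C$ denote positive universal constants that may change, while $C_0,\dots,C_3$ are fixed, sufficiently large universal constants. Put

$$\Lambda=\log(dk/\varepsilon).$$

Running time counts arithmetic operations, square roots and comparisons of real numbers, and draws of observations or Gaussian variables.

## 2. Estimation

To *standardize* means to change coordinates affinely so that a fresh sample has mean zero and identity covariance.

### 2.1. The preliminary estimator

The procedure $\mathrm{List}(B,\eta,\delta)$ takes $B\ge1$, $\eta,\delta\in(0,1)$, and $2N$ draws from a log-concave distribution. Set

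$$
\begin{gathered}
\gamma=\eta^2/49,\qquad W=6C_1B\log d,\qquad D=\lceil 5W^2/\gamma\rceil,\\
L=(2W+1)/\gamma,\qquad J=\lceil e^{C_2D}\rceil,\qquad N=\lceil \delta^{-1}d^{C_3D}\rceil .
\end{gathered}\tag{2.1}
$$

Standardize with $N$ of the draws, and call the others $X_1,\dots,X_N$. Start with $\mathcal W=\emptyset$ and repeat two steps.

**Step 1.** Use the ellipsoid method, with the budget of Lemma 12, to seek a linear functional $\widetilde{\mathbb E}$ on polynomials in $v\in\mathbb R^d$ of degree at most $2D+2$ such that

$$
\widetilde{\mathbb E}1=1,\qquad \widetilde{\mathbb E}q^2\ge0\ \ (\deg q\le D+1),\qquad \widetilde{\mathbb E}[pq^2]\ge0\ \ (\deg q\le D). \tag{2.2}
$$

Here $p$ ranges over the polynomials

$$1-|v|^2,\qquad |v|^2-1+\gamma,\qquad 4B-X_i\cdot v\ \ (i\le N),\qquad 1-8\gamma-w\cdot v\ \ (w\in\mathcal W).$$

**Step 2.** Draw $G$. Use symmetric Gaussian elimination to look for $q$ of degree at most $D$ with

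$$\widetilde{\mathbb E}\big[\{(1-\gamma)L-G\cdot v\}q^2\big]<0 .$$

If one exists, set $w=\widetilde{\mathbb E}[q^2v]/\widetilde{\mathbb E}q^2$. The trial succeeds if $|w|\ge1-2\gamma$. Make up to $\lceil e^{L^2}\log(4J/\delta)\rceil$ trials, and add the first successful $w$ to $\mathcal W$.

Stop when either step fails or $|\mathcal W|=J$. Return the functions $x\mapsto-w\cdot x$, $w\in\mathcal W$, expressed in the original coordinates.

### 2.2. The final estimator

Set

$$
\begin{gathered}
R=\frac{5d}{\sqrt\varepsilon},\qquad \kappa=\frac{\varepsilon}{16kR},\qquad \zeta=\frac{\varepsilon}{32k},\qquad \tau=e^{-C_0\Lambda},\qquad B=2+2\log\frac2{\kappa\tau},\\
T=\Big\lceil16B\log\frac B\tau\Big\rceil,\qquad \eta=\Big(32\log\frac{2T}{\kappa\tau}\Big)^{-1},\qquad \delta=\frac{\varepsilon}{12k(T+1)} .
\end{gathered}\tag{2.3}
$$

Standardize with $N$ observations. In the new coordinates let $Q=[-R/\sqrt d,R/\sqrt d]^d$, so that $|x|\le R$ on $Q$.

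We grow a tree of convex regions, with root $\mathbb R^d$ and depth at most $T$. At a region $A$, do the following.

1. Draw $\lceil6N/(\kappa\tau\delta)\rceil$ fresh observations and keep the first $3N$ that lie in $A$. If there are too few, discard the region.
2. On $N$ of them, find an affine $g$ with $|\nabla g|=1$ whose mean square is within a factor 2 of the minimum. This is an eigenvalue problem. Record $g$ and $-g$ as *candidates*.
3. If the depth is less than $T$, run $\mathrm{List}(B,\eta,\delta)$ on the other $2N$. For each returned $f$, create the child $A\cap\{f\le0\}$.

There are at most $J^*=2(J+1)^T$ candidates. Draw $\lceil8J^*\varepsilon^{-1}\log(4J^*/\varepsilon)\rceil$ further observations. A candidate $g$ *survives* if $g\ge-\zeta$ at all of those that lie in $Q$. The estimator is

$$\widehat P=Q\cap\bigcap_{g\text{ survives}}\{g\ge-\zeta\}. \tag{2.4}$$

## 3. Illustration

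Two examples explain the tuning. This section is informal and is not used in the proofs.

If $\mu$ is uniform on a cube, each facet lies $\sqrt3$ standard deviations from the mean, and the density of $\ell_j$ has a jump of order one at zero. Now let $\nu$ be standard Gaussian and $P=\{x:x_j\le b,\ j\le k\}$, with $k\le d$ and $\nu(P)=1/2$. Then $b$ is about $\sqrt{2\log k}$, and each facet removes only about $1/k$ of the mass. Together, however, the facets remove half of it. We must therefore find jumps of inverse polynomial size.

Log-concave tails place every such jump within $O(\Lambda)$ standard deviations of the mean. This is the role of $B$. Once the direction of $\ell_j$ is known roughly, cutting at the mean moves the remaining data toward the facet. Standardizing again magnifies the remaining error, so the same rough procedure can reduce it further.

## 4. Consistency of the Preliminary Estimator

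We work under the following assumption.

**Assumption 1.** (i) $d\ge2$, $0<\varepsilon\le1/2$, and $k$ is known. (ii) The measure $\nu$ has a log-concave Lebesgue density, and $0<\nu(P)<\infty$.

An upper bound on $k$ suffices in (i), since constraints may be repeated. By (ii), $\mu$ and its restrictions to convex sets of positive measure are log-concave. Nothing is assumed about angles between facets, their sizes, or the rank of their normals.

The first result does not refer to a polytope.

**Theorem 1 (Rough recovery of all nearby boundaries).** *Let $\mu$ be any probability measure with a log-concave density on $\mathbb R^d$, $d\ge2$. The procedure $\mathrm{List}(B,\eta,\delta)$ returns at most $J$ functions in time*

$$\delta^{-C}\exp\{CD(\log d+\eta^{-2})\}.$$

*With probability at least $1-\delta$, the following holds. For every nonconstant affine $\ell$ with $\ell\ge0$ $\mu$-almost surely and $\mu\ell\le B\sigma_\mu(\ell)$, some returned $f$ satisfies*

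$$\Big\|f-\frac{\ell-\mu\ell}{\sigma_\mu(\ell)}\Big\|_{L^2(\mu)}\le\eta .$$

Since $D$ is of order $(B\log d/\eta)^2$, the cost is quasi-polynomial when $B$ and $1/\eta$ are polylogarithmic. Theorem 1 alone would not give inverse polynomial accuracy at that cost.

**Remark 1.** The set of all $v$ satisfying the sample constraints is too large to work with, because some member of it will usually violate the constraint of a new observation. A single solution of (2.2), in contrast, has far fewer than $N$ parameters. Its constraints therefore extend to most new observations, simultaneously for all reweightings $q^2$. This is the reason for using the relaxation.

## 5. Error Bounds

Except with probability $\varepsilon/4$, the first standardization in Section 2.2 gives

$$|\mathbb EX|\le1,\qquad I/2\preceq\operatorname{Cov}X\preceq2I,\qquad X\sim\mu; \tag{5.1}$$

see (F5) in Appendix A. In Sections 5.1 and 5.2 we condition on such a standardization and scale each $\ell_j$ so that $|\nabla\ell_j|=1$. Call facet $j$ *visible* if

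$$\mu(0\le\ell_j\le\tau)\ge\kappa\tau. \tag{5.2}$$

This says that a thin strip along the facet has mass at least proportional to its width. It plays the role of the discontinuity condition in Lee, Seo and Shin (2016). We do not assume (5.2). It only divides the analysis into two cases.

### 5.1. Case I. No visible jump

Facets that violate (5.2) can all be omitted at once.

**Theorem 2.** *Let Assumption 1 and (5.1) hold. If $P'\subseteq Q$ is convex and $\ell_j\ge-2\zeta$ on $P'$ for every visible $j$, then $\nu(P')\le(1+\varepsilon/2)\nu(P)$.*

Although no observation falls outside $P$, log-concavity bounds the mass outside a facet by the mass just inside it.

### 5.2. Case II. Visible jump

**Theorem 3.** *Let Assumption 1 and (5.1) hold. With probability at least $1-\varepsilon/4$, for every visible $j$ some candidate $g$ satisfies $\sup_Q|g-\ell_j|\le\zeta$.*

The proof follows one branch of the tree. Along it, the mean of $\ell_j$ decreases geometrically while most of the strip in (5.2) is retained. The retained strip keeps the facet within $B$ standard deviations of the mean, so Theorem 1 applies again at the next step.

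### 5.3. The main result

**Theorem 4.** *Let Assumption 1 hold. The estimator (2.4) uses at most $\exp\{C\log^8(dk/\varepsilon)\}$ observations and operations. With probability at least $1-\varepsilon$,*

$$\nu(\widehat P\triangle P)\le\varepsilon\,\nu(P).$$

The two problems in the introduction are special cases.

**Corollary 5.** *Each of the following can be done in time $\exp\{C\log^8(dk/\varepsilon)\}$, with probability at least $1-2\varepsilon$.*

*(i) From uniform points in a bounded, full-dimensional polytope $P$ with at most $k$ facets, compute a polytope $\widehat P$ with $\operatorname{vol}(\widehat P\triangle P)\le\varepsilon\operatorname{vol}(P)$.*

*(ii) From examples drawn from an unknown log-concave density and labeled by an intersection of $k$ halfspaces, compute an intersection of halfspaces with classification error at most $\varepsilon$.*

For Gaussian data and fixed $\varepsilon$, the algorithm of Klivans, O'Donnell and Servedio (2008) remains faster and tolerates label noise. Our gain in that setting is that $\log(1/\varepsilon)$ replaces $1/\varepsilon$ in the exponent.

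## 6. A Computational Lower Bound

A *statistical query* algorithm with tolerance $\xi$ does not see observations. It submits functions $\varphi:\mathbb R^d\to[-1,1]$ and receives numbers within $\xi$ of $\mu\varphi$. The next result uses the hidden direction method of Diakonikolas, Kane and Stewart (2017).

**Theorem 6.** *There is $c>0$ such that the following holds whenever $d\ge1/c$ and $\exp(-d^{1/3})\le\varepsilon\le c$. Suppose that a statistical query algorithm has tolerance $\xi\ge d^{-c\log(1/\varepsilon)}$. Suppose also that it achieves $\nu(\widehat P\triangle P)\le\varepsilon\nu(P)$ with probability at least $1/2$ in every model (1.1) with $k=1$. Then it makes at least $\exp(c\sqrt d)$ queries.*

For $\varepsilon=1/d$, such an algorithm needs either $\exp(c\sqrt d)$ queries or tolerance below $\exp(-c\log^2d)$. In this sense the quasi-polynomial form of Theorem 4 is necessary.

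## 7. Conclusions

We have shown that every polytope with polynomially many facets can be learned from log-concave samples in quasi-polynomial time. Statistical query algorithms need quasi-polynomial resources for the same problem.

Three questions remain. First, the hard instances of Theorem 6 are neither uniform nor labeled, so we do not decide whether the two special cases in Corollary 5 admit polynomial time. Second, we have not optimized the exponent 8. Third, our estimator uses quasi-polynomially many observations and may have quasi-polynomially many facets. It would be useful to make both numbers polynomial.

## Appendix A. Facts on Log-Concave Measures

Affine images of log-concave vectors are log-concave. Below, $Z\not\equiv0$ is an affine function of such a vector.

- **(F1)** $\mathbb P(|Z|\ge u(\mathbb EZ^2)^{1/2})\le e^{1-u}$ for $u>0$.
- **(F2)** If $Z$ is nonconstant, its density is at most $(\operatorname{Var}Z)^{-1/2}$. A log-concave density on $\mathbb R^2$ with covariance at least $I/2$ is at most $C$.
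- **(F3)** If $Z\ge0$, then $\mathbb EZ^2\le2(\mathbb EZ)^2$.
- **(F4)** If $\nu$ has a log-concave density, then $\nu((1-t)A+tA')\ge\nu(A)^{1-t}\nu(A')^t$ for convex $A,A'$ and $0<t<1$.

See Lovász and Vempala (2007, Section 5) for (F1) and (F2), Karlin, Proschan and Barlow (1961) for (F3), and Prékopa (1971) for (F4).

By (F1), an isotropic log-concave $X$ has coordinates with bounded fourth moments. The empirical second moment matrix of $(1,X)$, based on $n$ draws, therefore has mean squared Frobenius error at most $Cd^2/n$. Markov's inequality and affine invariance give the last fact.

- **(F5)** Let $\gamma,\delta\in(0,1)$ and $n\ge Cd^2/(\gamma^2\delta)$. With probability at least $1-\delta/4$, the empirical mean of $f^2$ is within a factor $1\pm\gamma/4$ of its expectation for all affine $f$. On this event, standardizing gives $|\mathbb EX|\le\gamma$ and $\|\operatorname{Cov}X-I\|\le\gamma$.

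The number $N$ in (2.1) is large enough for (F5).

The next lemma is a form of the comparison of Bizeul and Klartag (2025). The method goes back to Eldan and Lehec (2014), who proved the reverse inequality. We include a proof of the version we use.

**Lemma 7 (Gaussian comparison).** *Let $X$ be log-concave and satisfy (5.1). If $K$ contains $0$ and lies in the unit ball, then*

$$\mathbb Eh_K(G)\le C_1(\log d)\{\mathbb Eh_K(X)+1\}.$$

**Proof.** Write $X=\mathbb EX+\Sigma^{1/2}X_0$ with $X_0$ isotropic, and let $K'=\Sigma^{1/2}K/\sqrt2$. This set lies in the unit ball, and $h_{K'}(X_0)\le h_K(X)+1$. Since $\Sigma\succeq I/2$, Jensen's inequality gives $\mathbb Eh_{K'}(G)\ge\mathbb Eh_K(G)/2$. We may thus assume that $X$ is isotropic. As $h=h_K$ is Lipschitz, conditioning on a large ball, restoring isotropy and passing to the limit lets us also assume bounded support.

We use two known results. The first is due to Klartag (2023): a log-concave $Y$ in $\mathbb R^d$ satisfies, for smooth $\varphi$,

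$$\operatorname{Var}\varphi(Y)\le C(\log d)\,\|\operatorname{Cov}Y\|\,\mathbb E|\nabla\varphi(Y)|^2. \tag{A.1}$$

The second is stochastic localization (Eldan, 2013; Lee and Vempala, 2024). There are a standard Brownian motion $\beta$ and a martingale $(\mu_t)$ of log-concave probability measures, starting at the law of $X$, whose means $a_t$ and covariances $\Sigma_t$ satisfy

$$da_t=\Sigma_t\,d\beta_t,\qquad d\Sigma_t=\sum_iH_{i,t}\,d\beta_t^{(i)}-\Sigma_t^2\,dt .$$

Here $H_{i,t}=\mathbb E_t[Y_iYY']$, where under $\mathbb E_t$ the vector $Y+a_t$ has law $\mu_t$.

Let $\theta$ be the first time that $\|\Sigma_t-I\|=1/2$. For $t\le\theta$ and a unit vector $u$, put $H=\sum_iu_iH_{i,t}$. By Cauchy–Schwarz and (A.1),

$$\|H\|_F^2=\operatorname{Cov}_t(u\cdot Y,\ Y'HY)\le C\sqrt{\log d}\,\|H\|_F .$$

Symmetry of the third moment tensor gives $u'\sum_iH_{i,t}^2u=\|H\|_F^2$. Hence $\|\sum_iH_{i,t}^2\|\le C\log d$.

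Let $M_t=\int_0^{t\wedge\theta}\sum_iH_{i,s}\,d\beta_s^{(i)}$. The second derivative of $\operatorname{tr}e^{\lambda M}$ in a symmetric direction $H$ is at most $\lambda^2\operatorname{tr}(e^{\lambda M}H^2)$, because $(e^x-e^y)/(x-y)\le(e^x+e^y)/2$. Itô's formula and Gronwall's inequality give

$$\mathbb E\operatorname{tr}e^{\lambda M_t}\le d\exp(C\lambda^2t\log d),\qquad\lambda\in\mathbb R .$$

If $\theta\le t\le1/16$, then $\|M_t\|\ge1/2-9t/4\ge1/4$. Thus $\mathbb P(\theta\le t)\le2d\exp\{-c/(t\log d)\}$. Fix $t=c'/\log^2d\le1/16$, with $c'$ so small that this probability is at most $1/d$.

The martingale $\bar a_s=a_{s\wedge\theta}+\beta_s-\beta_{s\wedge\theta}$ has instantaneous covariance at least $I/4$. The function $U(s,x)=\mathbb Eh(x+\tfrac12\sqrt{t-s}\,G)$ is convex and Lipschitz in $x$, and $\partial_sU+\Delta U/8=0$. So $U(s,\bar a_s)$ is a submartingale, and

$$\tfrac12\sqrt t\,\mathbb Eh(G)\le\mathbb Eh(\bar a_t)\le\mathbb Eh(a_{t\wedge\theta})+\{t\,d\,\mathbb P(\theta\le t)\}^{1/2}\le\mathbb Eh(X)+\sqrt t .$$

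The last step uses Jensen's inequality and optional stopping. Dividing by $\sqrt t/2$ proves the lemma. ∎

## Appendix B. Proofs for Section 4

We work in the standardized coordinates of Section 2.1, conditionally on the event in (F5). Then (5.1) holds and $\mathbb E|X|^2\le3d$. For a solution $\widetilde{\mathbb E}$ of (2.2), define

$$K=\{\widetilde{\mathbb E}[q^2v]:\ \deg q\le D,\ \widetilde{\mathbb E}q^2\le1\},$$

$$S=\{x:\ \widetilde{\mathbb E}[(4B-x\cdot v)q^2]\ge0\ \text{ whenever }\deg q\le D\}.$$

**Lemma 8 (Basic inequalities).** *The set $K$ contains $0$ and lies in the unit ball. We have $h_K\le4B$ on $S$, and $w\cdot w'\le1-8\gamma$ for $w\in K$ and $w'\in\mathcal W$. For $q_1,q_2$ of degree at most $D$,*

$$|\widetilde{\mathbb E}[q_1q_2\,x\cdot v]|\le\max\{h_K(x),h_K(-x)\}\,(\widetilde{\mathbb E}q_1^2\ \widetilde{\mathbb E}q_2^2)^{1/2}. \tag{B.1}$$

**Proof.** For a unit vector $u$, the polynomial $|v|^2-(u\cdot v)^2$ is a sum of squares of linear forms. Cauchy–Schwarz for the positive semidefinite form $\widetilde{\mathbb E}[q_1q_2]$ gives

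$$(\widetilde{\mathbb E}[q^2u\cdot v])^2\le\widetilde{\mathbb E}q^2\ \widetilde{\mathbb E}[q^2|v|^2]\le(\widetilde{\mathbb E}q^2)^2 .$$

This proves the first claim. It also shows that $\widetilde{\mathbb E}q^2=0$ implies $\widetilde{\mathbb E}[q^2v]=0$, so the division in Step 2 is valid. The two linear bounds follow from the definition of $S$ and from (2.2). Inequality (B.1) holds for $q_1=q_2$ by the definition of $K$. The general case follows from $4q_1q_2=(q_1+q_2)^2-(q_1-q_2)^2$, after replacing $(q_1,q_2)$ by $(tq_1,q_2/t)$ and optimizing over $t$. ∎

**Lemma 9 (Extension to new observations).** *With probability at least $1-\delta/4$, every solution of (2.2), for every $\mathcal W$, satisfies $\mu(S^c)\le1/(3dJ)$.*

**Proof.** The functional has $M\le(d+1)^{2D+2}$ parameters. Membership in $S$ means that a symmetric matrix $A$ of order at most $M$ is positive semidefinite. This holds exactly when all coefficients of $\det(tI+A)$ are nonnegative. These are at most $M$ polynomial inequalities, each of degree at most $2M$ in the parameters and $x$.

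A class described by $s$ polynomial inequalities of degree $\Delta$ with $M$ parameters has VC dimension at most $2M\log_2(8e\Delta s)$ (Goldberg and Jerrum, 1995). Our class thus has dimension $V\le CM^2$.

By Blumer, Ehrenfeucht, Haussler and Warmuth (1989), if $N\ge C\alpha^{-1}\{V\log(1/\alpha)+\log(4/\delta)\}$, then with probability at least $1-\delta/4$ every set in the class that contains the sample has measure at least $1-\alpha$. Take $\alpha=1/(3dJ)$. The condition on $N$ holds for large $C_3$, and (2.2) says that $S$ contains the sample. ∎

The next lemma is the central step.

**Lemma 10 (Small width forces a long vector).** *Suppose that $\mathbb Eh_K(G)\le W$, and let $r=\sup_{w\in K}|w|$. Then*

$$r^2\ge1-\gamma-\frac{1+4W^2}{2D}.$$

*In particular, $r>1-\gamma$.*

**Proof.** Define the polynomials

$$Y(x)=\widetilde{\mathbb E}(x\cdot v)^{2D-2},\qquad Z(x)=\widetilde{\mathbb E}(x\cdot v)^{2D},\qquad V(x)=\widetilde{\mathbb E}[(x\cdot v)^{2D-1}v].$$

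Then $Y,Z\ge0$, $x\cdot V=Z$ and $\nabla Z=2DV$. By (2.2),

$$\operatorname{div}V=(2D-1)\widetilde{\mathbb E}[(x\cdot v)^{2D-2}|v|^2]\ge(2D-1)(1-\gamma)Y .$$

Apply (B.1) with $q_1=(x\cdot v)^{D-1}$ and $q_2=(x\cdot v)^D$, first in an arbitrary unit direction and then in the direction $x$. With $H(x)=h_K(x)+h_K(-x)$, this gives

$$|V|^2\le r^2YZ,\qquad Z\le H^2Y. \tag{B.2}$$

Each $|v|^{2j}$ is a sum of squares, so (2.2) gives $\widetilde{\mathbb E}|v|^{2D}\ge(1-\gamma)^D$. Hence $\mathbb EZ(G)=(2D-1)!!\,\widetilde{\mathbb E}|v|^{2D}>0$. Thus $Z$ is a nonzero polynomial, and $Z(G)>0$ almost surely.

For $\lambda>0$, let $F=V/(\lambda+Z)$. This vector field is smooth, and it and its derivatives grow at most polynomially. We have $x\cdot F\le1$, and by (B.2),

$$\operatorname{div}F=\frac{\operatorname{div}V}{\lambda+Z}-\frac{2D|V|^2}{(\lambda+Z)^2}\ge\frac{\omega Y}{\lambda+Z},\qquad \omega=(2D-1)(1-\gamma)-2Dr^2 .$$

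Gaussian integration by parts now yields

$$1\ge\mathbb E[G\cdot F(G)]=\mathbb E\operatorname{div}F(G)\ge\omega\,\mathbb E\frac{Y(G)}{\lambda+Z(G)} .$$

As $\lambda\downarrow0$, the last expectation increases to $\mathbb E[Y(G)/Z(G)]$. By (B.2) and Jensen's inequality, this limit is at least $\mathbb E[H(G)^{-2}]\ge(2W)^{-2}$. Therefore $\omega\le4W^2$, which gives the stated bound.

Finally, $W\ge1$ and (2.1) imply $r^2\ge1-3\gamma/2>(1-\gamma)^2$. ∎

**Lemma 11 (Rounding).** *If $\mathbb Eh_K(G)\le W$, each trial in Step 2 succeeds with probability at least $e^{-L^2}$.*

**Proof.** By Lemma 10, choose $w_*\in K$ with $|w_*|\ge1-\gamma$. Write $G=s\,w_*/|w_*|+G_0$, where $G_0\perp w_*$ is independent of the standard normal variable $s$. Jensen's inequality gives $\mathbb Eh_K(G_0)\le W$, and $h_K\ge0$. Since $L\ge49$, the event

$$L<s\le L+1,\qquad h_K(G_0)\le2W$$

has probability at least $\tfrac12\mathbb P(L<s\le L+1)\ge e^{-L^2}$.

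On this event $G\cdot w_*>(1-\gamma)L$. The trial therefore finds some $w\in K$ with $G\cdot w>(1-\gamma)L$. But $G\cdot w\le L|w|+1+2W=L|w|+\gamma L$. Hence $|w|\ge1-2\gamma$. ∎

**Lemma 12 (Solving the program).** *Suppose that $\max_i|X_i|\le\Gamma:=(12dN/\delta)^{1/2}$. Suppose also that a unit vector $a$ satisfies $a\cdot X_i\le3B$ for all $i$ and $a\cdot w\le1-9\gamma$ for all $w\in\mathcal W$. Then the ellipsoid method finds a solution of (2.2) within $N^C$ operations.*

**Proof.** Every solution satisfies $\widetilde{\mathbb E}[q^2v_i^2]\le\widetilde{\mathbb E}q^2$ for $\deg q\le D$. Induction and Cauchy–Schwarz then place all its moments in $[-1,1]$. Symmetric Gaussian elimination provides a separation oracle. It remains to find a ball inside the feasible set.

Let $r_0=\gamma/(8\Gamma)$. On the cube with center $(1-\gamma/4)a$ and half-side $r_0/\sqrt d$, each constraint polynomial $p$ is at least $\gamma/8$. Let $\mathbb E_0$ denote the uniform average over this cube. Expanding in products of Legendre polynomials shows that a polynomial $q$ of degree at most $D+1$ has coefficient norm at most $(Cd^2/r_0)^{D+1}(\mathbb E_0q^2)^{1/2}$.

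So at $\widetilde{\mathbb E}=\mathbb E_0$, each matrix in (2.2) has least eigenvalue at least $(\gamma/8)(Cd^2/r_0)^{-2D-2}$. The matrices depend linearly on the moments, with Lipschitz constant at most $N^C$. Within the hyperplane $\widetilde{\mathbb E}1=1$, the feasible set therefore contains a ball of radius $N^{-CD}$.

The number of ellipsoid iterations is polynomial in the number of moments and in the logarithm of the ratio of the outer and inner radii (Grötschel, Lovász and Schrijver, 1988). Both are at most $N^C$, as is the cost of each iteration. ∎

**Proof of Theorem 1.** The bounds on time and list size follow from the budgets in the procedure, since $L^2\le2D/\gamma$.

Assume that the events in (F5) and Lemma 9 hold, and that $\max_i|X_i|\le\Gamma$. The last event fails with probability at most $\delta/4$, by Markov's inequality.

Let $K'$ be either the set $K$ of a solution found in Step 1, or $\mathcal W\cup\{0\}$ at any stage. By Lemma 8, $h_{K'}\le4B$ on an intersection of at most $J$ sets $S$. The complement of that intersection has measure at most $1/(3d)$. Since $h_{K'}(x)\le|x|$, Cauchy–Schwarz gives $\mathbb Eh_{K'}(X)\le4B+1$. By Lemma 7,

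$$\mathbb Eh_{K'}(G)\le W. \tag{B.3}$$

Lemma 11 now shows that Step 2 never fails, except with total probability $\delta/4$.

Distinct $w,w'\in\mathcal W$ satisfy

$$|w-w'|^2\ge2(1-4\gamma)-2(1-8\gamma)=8\gamma .$$

Sudakov's inequality and (B.3) give $c(\gamma\log|\mathcal W|)^{1/2}\le W$ whenever $\mathcal W\ne\emptyset$. For large $C_2$ this forces $|\mathcal W|<J$. The procedure must therefore stop because Step 1 fails.

Let $\ell$ be as in the theorem, scaled so that $\ell(x)=b-a\cdot x$ with $|a|=1$. Then $b=\mu\ell+a\cdot\mathbb EX\le\sqrt2B+1\le3B$. The sample lies in the support of $\mu$, so $a\cdot X_i\le3B$ for all $i$. Since Step 1 failed, Lemma 12 gives $w\in\mathcal W$ with $a\cdot w>1-9\gamma$. Hence $|a-w|^2\le18\gamma$.

With $\sigma=\sigma_\mu(\ell)$, we have $|1/\sigma-1|\le\gamma$. For $f(x)=-w\cdot x$ it follows that

$$\Big\|f-\frac{\ell-\mu\ell}{\sigma}\Big\|_{L^2(\mu)}\le\sqrt2\,|w-a/\sigma|+|\mathbb EX|\le\sqrt2(\sqrt{18\gamma}+\gamma)+\gamma\le7\sqrt\gamma=\eta .\qquad∎$$

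## Appendix C. Proofs for Section 5

**Proof of Theorem 2.** Put $t_j=2\zeta$ if facet $j$ is visible, and $t_j=2R$ otherwise. Since $\ell_j(\mathbb EX)\ge0$, every $\ell_j$ is at least $-(R+1)$ on $Q$. Thus $\ell_j\ge-t_j$ on $P'$ for all $j$.

Let $s=\tau/(2R)$ and $P_-=\{x:\ell_j(x)\ge st_j\text{ for all }j\}$. If $j$ is not visible, then

$$\mu(\ell_j<st_j)\le\kappa\tau=\frac{\varepsilon s}{8k}.$$

If $j$ is visible, (F2) gives $\mu(\ell_j<st_j)\le4\zeta s=\varepsilon s/(8k)$. Hence $\nu(P_-)\ge(1-\varepsilon s/8)\nu(P)$.

We have $(P_-+sP')/(1+s)\subseteq P$. By (F4), $\nu(P)^{1+s}\ge\nu(P_-)\nu(P')^s$. Therefore

$$\frac{\nu(P')}{\nu(P)}\le(1-\varepsilon s/8)^{-1/s}\le e^{\varepsilon/4}\le1+\varepsilon/2.\qquad∎$$

For the next two lemmas, fix a visible facet. Write $\ell=\ell_j$ and $E=\{0\le\ell\le\tau\}$, and let $A$ be a convex set with

$$\mu(A\cap E)\ge\kappa\tau/2. \tag{C.1}$$

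The first lemma tightens the current bound on $\ell$.

**Lemma 13.** *Suppose that $m=\mu_A\ell\ge2\tau$, and put $\sigma=\sigma_{\mu_A}(\ell)$ and $z=(\ell-m)/\sigma$. Then $m\le B\sigma$. If $f$ is affine with $\|f-z\|_{L^2(\mu_A)}\le\eta$, then $A'=A\cap\{f\le0\}$ satisfies*

$$\mu(A'\cap E)\ge\mu(A\cap E)-\frac{\kappa\tau}{2T},\qquad \mu_{A'}\ell\le\Big(1-\frac1{16B}\Big)m .$$

**Proof.** On $E$ we have $z\le-m/(2\sigma)$. By (C.1) and (F1),

$$\kappa\tau/2\le\mu_A(E)\le e^{1-m/(2\sigma)},$$

which gives $m\le B\sigma$.

By (F3), $\sigma\le m$, so $z\le-1/2$ on $E$. A point of $A\cap E$ can thus be removed only if $f-z>1/2$ there. By (F1) and (2.3), such points have $\mu$-measure at most $e^{1-1/(2\eta)}\le\kappa\tau/(2T)$.

By (F2), the density of $z$ under $\mu_A$ is at most one. Hence $\mu_A|z|\ge1/4$, and since $z$ is centered, $\mu_A\min(z,0)\le-1/8$. As $\eta\le1/32$,

$$\mu_A(z1\{f\le0\})\le\mu_A\min(f,0)+\eta\le-\tfrac18+2\eta\le-\tfrac1{16}.$$

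Dividing by $\mu_A(A')\in(0,1]$ gives $\mu_{A'}z\le-1/16$. Thus $\mu_{A'}\ell\le m-\sigma/16\le m-m/(16B)$. ∎

The second lemma recovers the facet from a thin region.

**Lemma 14.** *Suppose that $\mu_A\ell<2\tau$. Let $g$ be affine with $|\nabla g|=1$ and $\mu_Ag^2\le8\mu_A\ell^2$. If $C_0$ is large enough, then one of $g$ and $-g$ is within $\zeta$ of $\ell$ throughout $Q$.*

**Proof.** By (F3), $\mu_Ag^2\le64\tau^2$. Markov's inequality shows that

$$E'=\{|g|\le16\tau,\ 0\le\ell\le8\tau\}$$

has $\mu_A(E')\ge1/2$. By (C.1), $\mu(E')\ge\kappa\tau/4$.

Choose the sign of $g$ so that the angle $\vartheta$ between $\nabla g$ and $\nabla\ell$ is at most $\pi/2$. If $\vartheta>0$, the projection of $E'$ onto their span is a parallelogram of area $256\tau^2/\sin\vartheta$. By (F2), $\kappa\tau/4\le C\tau^2/\sin\vartheta$. In all cases, $u=\nabla g-\nabla\ell$ therefore satisfies $|u|\le C\tau/\kappa$.

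By (5.1) and (F1),

$$\mu(|u\cdot x|>\sqrt3B|u|)\le e^{1-B}<\kappa\tau/4 .$$

So some $x_0\in E'$ has $|u\cdot x_0|\le\sqrt3B|u|$. For $x\in Q$,

$$|g(x)-\ell(x)|\le24\tau+|u\cdot(x-x_0)|\le C\tau(R+B)/\kappa .$$

Now $R$, $1/\kappa$ and $1/\zeta$ are at most $e^{C\Lambda}$, and $B\le CC_0\Lambda$, with $C$ independent of $C_0$. Since $\tau=e^{-C_0\Lambda}$ and $\Lambda\ge1$, the last bound is at most $\zeta$ for large $C_0$. ∎

**Proof of Theorem 3.** Fix a visible facet and start at $A_0=\mathbb R^d$. We follow a branch along which

$$\mu(A_t\cap E)\ge\kappa\tau\Big(1-\frac t{2T}\Big),\qquad t\le T. \tag{C.2}$$

This holds at the root by (5.2), and it implies (C.1).

Given the past, the work at a region satisfying (C.2) can fail in three ways. There may be too few observations in $A_t$. The expected waiting time for $3N$ of them is at most $6N/(\kappa\tau)$, so this has probability at most $\delta$. The event in (F5) may fail for the sample used to fit $g$. Finally, the conclusion of Theorem 1 may fail for $\mu_{A_t}$. Together these have probability at most $3\delta$. Suppose that none occurs along the branch.

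If $t<T$ and $\mu_{A_t}\ell\ge2\tau$, Lemma 13 shows that Theorem 1 applies to $\ell$. We pass to the child given by the resulting $f$. By Lemma 13, this child satisfies (C.2), and the mean of $\ell$ is multiplied by at most $1-1/(16B)$.

If any step is needed, then $\mu\ell\le\sqrt2B$ by Lemma 13 and (5.1). Since $\sqrt2Be^{-T/(16B)}<2\tau$, the branch reaches a region $A$ with $\mu_A\ell<2\tau$ by depth $T$. There, (F5) and the choice of $g$ give $\mu_Ag^2\le8\mu_A\ell^2$. Lemma 14 supplies the required candidate.

The branches for all visible facets visit at most $k(T+1)$ regions. The total failure probability is at most $3\delta k(T+1)=\varepsilon/4$. ∎

**Proof of Theorem 4.** Assume (5.1) and the conclusion of Theorem 3. A candidate within $\zeta$ of $\ell_j$ on $Q$ is at least $-\zeta$ on $P\cap Q$, so it survives. Hence $\ell_j\ge-2\zeta$ on $\widehat P$ for every visible $j$. Theorem 2 gives $\nu(\widehat P)\le(1+\varepsilon/2)\nu(P)$.

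A candidate with $\mu(Q\cap\{g<-\zeta\})>\varepsilon/(8J^*)$ survives with probability at most $\varepsilon/(4J^*)$. Except with probability $\varepsilon/4$, no such candidate survives. Also,

$$\mu(Q^c)\le\frac{3d}{R^2/d}\le\frac\varepsilon8 .$$

Thus $\mu(\widehat P^c)\le\varepsilon/4$, and

$$\nu(\widehat P\triangle P)=\nu(\widehat P)-\nu(P)+2\nu(P\setminus\widehat P)\le\varepsilon\,\nu(P).$$

The three exceptional events have total probability at most $3\varepsilon/4$.

For the running time, (2.1) and (2.3) give

$$B=O(\Lambda),\qquad \eta^{-1}=O(\Lambda),\qquad \log(1/\delta)=O(\Lambda),\qquad T=O(\Lambda^2),\qquad D=O(\Lambda^6).$$

The tree has $e^{O(DT)}=e^{O(\Lambda^8)}$ regions. By Theorem 1, each costs $e^{O(\Lambda^8)}$, including its sampling and fitting. The final screening also costs $e^{O(\Lambda^8)}$. ∎

**Proof of Corollary 5.** For (i), take $\nu$ to be Lebesgue measure.

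For (ii), let $n$ be the number of observations required by Theorem 4, and draw $\lceil n/\varepsilon^2\rceil$ labeled examples. Run the estimator on the first $n$ positive examples, or return the empty set if there are too few. If $\nu(P)\le\varepsilon$, the empty set is accurate enough. Otherwise there are too few positives with probability at most $\varepsilon$, by Markov's inequality. Theorem 4 covers the remaining case. ∎

## Appendix D. Proofs for Section 6

Let $\phi$ be the standard normal density, and define $b$ by $\int_b^\infty\phi=8\varepsilon$. For small $\varepsilon$, $b^2$ is of order $\log(1/\varepsilon)$.

**Lemma 15.** *There is $c'>0$ such that the following holds for all small $\varepsilon$, with $t=\lfloor c'b^2\rfloor$. There is a log-concave function $\psi$ with $3\phi/4\le\psi\le5\phi/4$ such that $\psi(x)1\{x\le b\}$ has the same moments as $\phi$ of orders $0,\dots,t$.*

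**Proof.** Let $\pi_i$ be the orthonormal polynomials for the weight $(1-y^2)^3$ on $[-1,1]$. By their three-term recurrence, the absolute coefficients of $\pi_i$ sum to at most $C^{i+1}$. With $y=2x/b$, put

$$p(x)=\frac2b(1-y^2)_+^3\sum_{i=0}^t\alpha_i\pi_i(y),\qquad \alpha_i=\int_b^\infty\pi_i(2x/b)\phi(x)\,dx .$$

Then $p$ is twice continuously differentiable and vanishes outside $[-b/2,b/2]$. By orthonormality, $\int qp=\int_b^\infty q\phi$ for every polynomial $q$ of degree at most $t$. Thus $\psi=\phi+p$ has the required moments.

For $i\le b^2/2$ and $b\ge2$,

$$\int_b^\infty(x/b)^i\phi(x)\,dx\le\phi(b)\int_0^\infty e^{is/b-bs}\,ds\le\phi(b).$$

Hence $|p|+|p'|+|p''|\le C^{t+1}\phi(b)$. The ratio $r=p/\phi$ therefore satisfies

$$|r|+|r'|+|r''|\le C^{t+1}b^2e^{-3b^2/8}\le1/4$$

when $c'$ is small and $b$ is large. This gives the bounds on $\psi$. It also gives $(\log\psi)''\le-1+r''/(1+r)<0$. ∎

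**Proof of Theorem 6.** Let $\mathcal N$ be standard Gaussian measure on $\mathbb R^d$. For a unit vector $v$, let $\nu_v$ have density $(\psi/\phi)(v\cdot x)$ with respect to $\mathcal N$, and let $P_v=\{v\cdot x\le b\}$. Then $\nu_v$ is log-concave and $\nu_v(P_v)=1$. The observation law $\mu_v$ has a density $L_v$ with respect to $\mathcal N$ satisfying $|L_v-1|\le1$.

Independent random unit vectors provide a set $\mathcal V$ of size at least $\exp(c''\sqrt d)$ with $|u\cdot v|\le\rho:=d^{-1/4}\le1/2$ for distinct members. By Lemma 15, the expansion of $L_v-1$ in orthonormal Hermite polynomials of $v\cdot x$ has coefficients $c_i$ that vanish for $i\le t$. For distinct $u,v\in\mathcal V$,

$$|\langle L_u-1,L_v-1\rangle_{\mathcal N}|=\Big|\sum_{i>t}c_i^2(u\cdot v)^i\Big|\le\rho^{t+1}.$$

For small $c$, the tolerance satisfies $\xi^2\ge2\rho^{t+1}$. Suppose that a query $\varphi$ has $|\mu_v\varphi-\mathcal N\varphi|>\xi$ for $n$ members of $\mathcal V$. Summing the corresponding functions $L_v-1$ with suitable signs and applying Cauchy–Schwarz gives

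$$n^2\xi^2\le n+n^2\rho^{t+1},\qquad\text{so that}\qquad n\le\rho^{-(t+1)}.$$

Next, one output cannot be accurate for two members $u,v$. Since $\nu_u,\nu_v\ge\mathcal N/2$, that would imply $\mathcal N(P_u\triangle P_v)\le4\varepsilon$. However, $b<u\cdot G\le2b$ has probability at least $6\varepsilon$. Given such a value, $v\cdot G$ is normal with mean at most $b$, so $v\cdot G\le b$ with probability at least $1/2$. By symmetry, $\mathcal N(P_u\triangle P_v)\ge6\varepsilon$.

Let the oracle answer $\mathcal N\varphi$ whenever that answer is permitted, and fix the algorithm's randomness. If it makes at most $q$ queries, it has the same transcript for all but $q\rho^{-(t+1)}$ members of $\mathcal V$. Its success probability for a uniformly chosen $v$ is therefore at most

$$\frac{1+q\rho^{-(t+1)}}{|\mathcal V|}.$$

Since $\rho^{-(t+1)}\le\exp(Cd^{1/3}\log d)$, success probability $1/2$ requires $q\ge\exp(c\sqrt d)$. ∎
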